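\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\nm}[1]{\|#1\|_{\W}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Convex models for the domains of $\mu$-synthesis]{Convex models for the symmetrized bidisc and the other domains of $\mu$-synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

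\begin{abstract}
The symmetrized bidisc $\G$ is the image of a matrix ball under the map $(\tr,\det)$. We show that all the domains of complex $\mu$-synthesis have a model of this kind, once larger matrices are allowed. If $E$ is a linear space of matrices, then every polynomial that equals $1$ at the origin and has no zero in the closed unit ball of $E$ is exactly $\det(I-K(\De\oplus\dots\oplus\De))$ for a strict contraction $K$. For the polydisc this answers a question of Grinshpan, Kaliuzhnyi-Verbovetskyi and Woerdeman, with $K$ of polynomial size in each fixed dimension. In the opposite direction, we give a three-point interpolation problem in $\G$ that has no solution, although its image under every holomorphic map into every convex set has one. Hence no family of test functions yields a Pick theorem for $\G$, and $\G$ is not a holomorphic retract of a convex domain.
\end{abstract}
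\maketitle

\section{Introduction}

The \emph{symmetrized bidisc} is the domain
\[
\G=\{(z+w,zw): z,w\in\D\}\subset\C^2,
\]
where $\D$ is the open unit disc. We write $\Gamma$ for the closure of $\G$, $\D^-$ for the closed disc and $\T$ for the circle. In \cite{ALY18} Agler, Lykova and Young analyse the rational $\Gamma$-inner functions. Their wider aim is a theory, comparable to that of Pick and Nevanlinna, of analytic maps from $\D$ into $\G$ and into the related domains of robust control.

The related domains are as follows. Let $E$ be a nonzero complex linear space of $k\times k$ matrices, with the operator norm, and let $B_E$ be its closed unit ball. For a $k\times k$ matrix $M$ put
\[
\chi_M(\De)=\det(I-M\De),\qquad
\mu_E(M)=\big(\inf\{\|\De\|:\De\in E,\ \chi_M(\De)=0\}\big)^{-1}.
\]
The number $\mu_E(M)$ is Doyle's \emph{structured singular value} \cite{Do}; it is $0$ if $\chi_M$ has no zero in $E$. Regard $\chi_M$ as a polynomial on $E$ and let $\G_E=\{\chi_M:\mu_E(M)<1\}$. The scalar $2\times2$ matrices give $\G$, and the diagonal $2\times 2$ matrices give the tetrablock \cite{AWY}.

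Classical interpolation theory concerns maps into convex sets, above all into matrix balls. There are two ways to bring it to bear on $\G_E$. One can express the points of $\G_E$ by means of a matrix ball, or one can map $\G_E$ into a convex set. We show that the first method is available for every $E$, and that the second cannot decide solvability even for $\G$.

The first method works well for $\G$. Every analytic map from $\D$ to $\G$ has the form $(\tr F,\det F)$ with $F$ analytic and contractive \cite{AY04T,ALY13b}. For diagonal matrices of size at most three, $\mu_E(M)$ is the infimum of $\|DMD^{-1}\|$ over invertible diagonal $D$ \cite{Do}, so that every point of $\G_E$ comes from a contraction. Treil \cite{Tr} showed that for large sizes this infimum can exceed $\mu_E(M)$ by an arbitrarily large factor.

One may still look for a contraction of larger size with the same polynomial. Grinshpan, Kaliuzhnyi-Verbovetskyi and Woerdeman \cite[Section 3]{GKW} asked whether every polynomial $p$ with $p(0)=1$ and no zero in the closed polydisc $(\D^-)^d$ can be written as
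\begin{equation}\label{rep}
p(z)=\det(I-KZ),\qquad Z=\diag(z_{i_1},\dots,z_{i_m}),
\end{equation}
with $\|K\|<1$. We call $m$ the \emph{size} of the representation. The answer is yes for $d\le2$ \cite{Ku,GKVVW1}; see \cite{BW} for a recent version on $\G$. For general $d$, and for products of matrix balls, the best result known to us is that $pq$ has such a representation for some auxiliary polynomial $q$ \cite{GKVVW2}. Our first main theorem removes the factor $q$, for every $E$. It is a corollary of Theorem \ref{general}. We write $\De^{(m)}$ for the direct sum of $m$ copies of $\De$.

\begin{theorem}\label{main1}
Let $E$ be any nonzero linear space of $k\times k$ matrices.
\begin{enumerate}
\item If a polynomial $p$ on $E$ has $p(0)=1$ and no zero in $B_E$, then there are $m\ge1$ and a matrix $K$ with $\|K\|<1$ such that
\[
p(\De)=\det(I-K\De^{(m)})\qquad(\De\in E).
\]
\item For every $k\times k$ matrix $M$,
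\[
\mu_E(M)=\inf\{\|K\|: m\ge1,\ \det(I-K\De^{(m)})=\chi_M(\De)\text{ on }E\}.
\]
\item Let $F$ be a rational $k\times k$ matrix function without poles in $\D^-$ such that $\mu_E(F(\la))<1$ on $\D^-$. There are $m\ge1$ and a rational matrix function $K$ with $\|K(\la)\|<1$ on $\D^-$ such that
\[
\det(I-K(\la)\De^{(m)})=\det(I-F(\la)\De)\qquad(\la\in\D^-,\ \De\in E).
\]
\end{enumerate}
\end{theorem}

Thus every instance of robust stability is an instance of the small gain theorem for a larger system with the same determinant.

The proof is constructive, and the second main theorem measures its cost on the polydisc. For $n\ge 1$ and $0<\delta\le1$, consider the polynomials $p$ in $d$ variables of total degree at most $n$ that have $p(0)=1$ and no zero in $e^{\delta}\D^d$. Let $m_d(n,\delta)$ be the least integer such that each of them has a representation \eqref{rep} of at most that size with $\|K\|<1$.

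\begin{theorem}\label{main2}
There are constants $C_d$ and $c>0$ such that
\[
\left(\binom{n+d}{d}-1\right)^{1/2}\le m_d(n,\delta)\le C_d\left(\frac n\delta\right)^{2d+2},
\]
and $m_d(n,\delta)\ge c\,\delta^{-1/4}$ whenever $d\ge5$ and $n\ge2$. There is a quadratic polynomial in five variables, with value $1$ at $0$ and no zero in the open polydisc, that has no representation \eqref{rep} with $\|K\|\le1$.
\end{theorem}

The second method produces necessary conditions for interpolation. If $\la_j\mapsto x_j$ is solvable by an analytic map from $\D$ to $\G$, and $\iota$ maps $\D\times\G$ holomorphically into a convex set $\Omega$, then $\la_j\mapsto\iota(\la_j,x_j)$ is solvable in $\Omega$. For example, let
\[
\Phi(z,s,p)=\frac{2zp-s}{2-zs}.
\]
The maps $\Phi(\upsilon(\la),s,p)$, with $\upsilon$ a Blaschke product of degree at most $\nu$, give the condition $\mathcal C_\nu$ of \cite{ALY13a}. For two nodes $\mathcal C_0$ is sufficient \cite{AY04}. It was conjectured in \cite{ALY13a} that $\mathcal C_{n-2}$ is sufficient for $n$ nodes, and Kamara \cite{Ka} disproved this. The third main theorem shows that no other choice of $\iota$ and $\Omega$ can repair the conjecture, nor can all choices together.

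\begin{theorem}\label{main3}
Let $\omega=e^{2\pi i/3}$, $r=19/20$ and $\kappa=(2-\sqrt3)/3$. Put
\begin{equation}\label{data}
\la_j=\omega^j/10,\qquad x_j=(r\la_j,\,-\kappa r^2\la_j^2)\in\G\qquad(j=0,1,2).
\end{equation}
There is no analytic map $h:\D\to\Gamma$ with $h(\la_j)=x_j$ for all $j$. However, for every convex subset $\Omega$ of a complex Banach space and every holomorphic map $\iota:\D\times\G\to\Omega$, there is an analytic map $g:\D\to\Omega$ with $g(\la_j)=\iota(\la_j,x_j)$ for all $j$.
\end{theorem}

It follows that $\G$ is not a holomorphic retract of any convex domain, of any dimension. This contains Costara's theorem \cite{Co} that $\G$ is not biholomorphic to a convex domain, and Edigarian's theorem \cite{Ed} that it cannot be exhausted by such domains.

We do not obtain a solvability criterion for interpolation into $\G_E$. Theorem \ref{main1} lifts solutions to a matrix ball, but an arbitrary contractive function of the larger size need not project back into $\G_E$. The exponents in Theorem \ref{main2} are not claimed to be sharp.

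\section{Equivalence of matrices and a Wiener algebra}

In this section and the next, $S$ denotes either $\C$ or the algebra of rational functions of $\la$ without poles in $\D^-$. It carries the supremum norm $\|\cdot\|_\infty$ over $\D^-$. Let $R$ be the algebra of polynomials on $E$ with coefficients in $S$. For $f\in R$ we write $f(0)\in S$ for the value at $\De=0$. A square matrix $A$ over $R$ is \emph{normalized} if $A(0)=I$, and \emph{stable} if $\det A$ has no zero in $\D^-\times B_E$.

\begin{definition}
Square matrices $A,A'$ over $R$, possibly of different sizes, are \emph{equivalent}, written $A\approx A'$, if
\[
U(A\oplus I)V=A'\oplus I'
\]
for some identity matrices $I,I'$ and some square matrices $U,V$ over $R$ with $\det U\det V=1$.
\end{definition}

This is an equivalence relation, and equivalent matrices have the same determinant. We need two standard identities. The second is Whitehead's lemma from algebraic $K$-theory; it is used for Banach algebras in \cite[Section 7]{Mi}.

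\begin{lemma}\label{ident}
{\rm(i)} If $X,Y$ are matrices over $R$ for which $XY$ and $YX$ are defined, then $I-XY\approx I-YX$.

{\rm(ii)} For $n\times n$ matrices $G,H$ over a commutative ring, put
\[
W(G,H)=\begin{bmatrix}2G-GHG& GH-I\\ I-HG&H\end{bmatrix}.
\]
Then $\det W(G,H)=1$. If $G$ is invertible then $W(G,G^{-1})=G\oplus G^{-1}$.
\end{lemma}

\begin{proof}
Block row and column operations reduce $\left[\begin{smallmatrix}I&X\\Y&I\end{smallmatrix}\right]$ both to $(I-XY)\oplus I$ and to $I\oplus(I-YX)$. This gives (i). For (ii), multiply out to see that
\[
W(G,H)=\begin{bmatrix}I&G\\0&I\end{bmatrix}
\begin{bmatrix}I&0\\-H&I\end{bmatrix}
\begin{bmatrix}I&G\\0&I\end{bmatrix}
\begin{bmatrix}0&-I\\I&0\end{bmatrix}.\qedhere
\]
\end{proof}

The point of (ii) is that the determinant is exactly $1$ when $H$ is only an approximate inverse of $G$. We next introduce a norm in which to approximate.

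\begin{definition}
A \emph{monomial} of degree $j\ge0$ is a product $c\,\ell_1\cdots\ell_j$, where $c\in S$ and the $\ell_i$ are linear functionals on $E$ of norm at most $1$. We call $\|c\|_\infty$ its \emph{weight}. For $f\in R$, let $\nm f$ be the infimum of the total weight over all expressions of $f$ as a finite sum of monomials.
\end{definition}

Clearly $\nm{\cdot}$ is subadditive and submultiplicative, and it dominates the supremum over $\D^-\times B_E$. It is therefore an algebra norm, with $\nm1=1$. Let $\W$ be the completion of $R$. Monomials are homogeneous in $\De$, so $\nm{f(0)}\le\nm f$. For the same reason, if $f(0)=0$ then monomials of degree $0$ may be omitted in the definition of $\nm f$.

For a matrix $Q=[q_{ab}]$ over $\W$ we put
\[
\nm Q=\max\Big\{\max_a\sum_b\nm{q_{ab}},\ \max_b\sum_a\nm{q_{ab}}\Big\}.
\]
This norm is submultiplicative. The norm of a direct sum is the largest of the norms of the summands.

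\begin{proposition}\label{wiener}
A stable normalized matrix $A$ over $R$ is invertible over $\W$, and $A^{-1}$ is a limit of normalized matrices over $R$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a character of $\W$. It has norm $1$. Its restriction to $S$ is evaluation at a point of $\D^-$. Its restriction to the dual space $E^*$ is linear of norm at most $1$, and so is evaluation at a point of $B_E$. Since $S$ and $E^*$ generate $R$, the character acts on $R$ as evaluation at a point of $\D^-\times B_E$. Hence $\varphi(\det A)\neq0$. By Gelfand theory $\det A$ is invertible in $\W$, and therefore so is $A$.

Choose matrices $H_\nu$ over $R$ that tend to $A^{-1}$. Then $AH_\nu\to I$, and so $H_\nu(0)\to I$. The matrices $H_\nu-H_\nu(0)+I$ are normalized and tend to $A^{-1}$.
\end{proof}

\section{Contractive representations}

The construction has two steps. We first exchange a stable matrix for an equivalent, larger one that is close to the identity. We then linearize it.

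\begin{proposition}\label{spread}
Let $A$ be a stable normalized matrix over $R$. There is a matrix $Q$ over $R$ such that $Q(0)=0$, $\nm Q<1$ and $A\approx I-Q$.
\end{proposition}

\begin{proof}
For $0\le t\le1$ let $A_t(\la,\De)=A(\la,t\De)$. These matrices are stable and normalized, and they depend continuously on $t$. By Proposition \ref{wiener} they form a continuous path of invertible matrices over $\W$ from $I$ to $A$. Put $G_j=A_{j/N}$ for $0\le j\le N$. By uniform continuity we may choose $N$ so that
\begin{equation}\label{steps}
\nm{G_jG_{j-1}^{-1}-I}\le\tfrac13,\qquad \nm{G_{j-1}^{-1}G_j-I}\le\tfrac13\qquad(1\le j\le N).
\end{equation}

Let $H_1,\dots,H_{N-1}$ be normalized matrices over $R$ of the same size as $A$. We work with $N\times N$ block matrices. For $j<N$ let $W_j$ be the identity matrix with $W(G_j,H_j)$ inserted in block rows and columns $j$ and $j+1$. Let $W_N=I\oplus\dots\oplus I\oplus A$. Define
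\begin{equation}\label{layers}
T=\Big(\prod_{j\text{ odd}}W_j\Big)\Big(\prod_{j\text{ even}}W_j\Big).
\end{equation}
The factors inside each bracket act on disjoint blocks. By Lemma \ref{ident}(ii), every factor except $W_N$ has determinant $1$, so $T\approx A$. Since $W(I,I)=I$, the matrix $T$ is normalized.

Now let each $H_j$ tend to $G_j^{-1}$, as Proposition \ref{wiener} permits. Then $W(G_j,H_j)\to G_j\oplus G_j^{-1}$, and so $T$ tends to a block diagonal matrix $T_\infty$. Recall that $G_0=I$ and $G_N=A$. The $j$th block of $T_\infty$ is $G_jG_{j-1}^{-1}$ for odd $j$ and $G_{j-1}^{-1}G_j$ for even $j$. By \eqref{steps}, $\nm{T_\infty-I}\le\frac13$. Hence $Q=I-T$ has norm less than $1$ for suitable $H_j$.
\end{proof}

\begin{example}
Let $A=p$ be a scalar and let $N=2$. Write $g(\De)=p(\De/2)$, and let $h$ be any polynomial. Then
\[
T=\begin{bmatrix}2g-g^2h&(gh-1)p\\1-gh&hp\end{bmatrix}
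\]
has determinant $p$. When $h$ is close to $1/g$, it is close to $g\oplus(p/g)$. In this way a factorization of $p$ into rational functions is imitated by a polynomial matrix, and no extra factor appears in the determinant.
\end{example}

The second step is a form of the usual linearization of a matrix polynomial. For the polydisc, the statement about determinants also follows from the results of \cite[Section 3]{GKW}.

\begin{proposition}\label{linear}
Let $Q$ be an $N\times N$ matrix over $R$ with $Q(0)=0$ and $\nm Q<1$. There are $m\ge1$ and a matrix $K$ over $S$ such that $\|K(\la)\|\le1$ on $\D^-$ and $I-Q\approx I-K\De^{(m)}$.
\end{proposition}

\begin{proof}
We may assume that $Q\ne0$. Write the entries of $Q$ as sums of nonzero monomials of positive degree, so that the total weight in each row and in each column is less than $1$. Index all these monomials by $i$. Let the $i$th be $c_i\ell_{i1}\cdots\ell_{ij_i}$, let it occur in position $(a_i,b_i)$, and let $w_i=\|c_i\|_\infty$.

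Let $\mathcal H$ be a Hilbert space with orthonormal basis $e_{ij}$, $1\le j\le j_i$. Call the vectors $e_{i1}$ \emph{first} and the vectors $e_{ij_i}$ \emph{last}. Let $f_1,\dots,f_N$ be the standard basis of $\C^N$. Define $\Lambda e_{ij}=\ell_{ij}e_{ij}$, and
\[
Je_{ij}=e_{i,j+1}\ \ (j<j_i),\qquad
Bf_b=\sum_{i:\,b_i=b}\sqrt{w_i}\,e_{i1},\qquad
Ce_{ij_i}=\frac{c_i}{\sqrt{w_i}}\,f_{a_i}.
\]
Let $J$ vanish on the last vectors, and let $C$ vanish on the other basis vectors.

The matrices $B^*B$ and $C(\la)C(\la)^*$ are diagonal. Their entries are bounded by the total weights of the columns and of the rows respectively. Hence $B$ and $C(\la)$ are contractions. The operator $J$ maps the span of the vectors that are not last isometrically onto the span of those that are not first. The operator $BC$ maps the span of the last vectors into the span of the first ones and vanishes on its orthogonal complement. Consequently
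\[
K_0=J+BC
\]
is a contraction for each $\la\in\D^-$.

The matrix $J\Lambda$ is nilpotent, so $I-J\Lambda$ has determinant $1$ and is invertible over $R$. The definitions give $C\Lambda(I-J\Lambda)^{-1}B=Q$. By Lemma \ref{ident}(i),
\begin{equation}\label{K0}
I-K_0\Lambda=(I-J\Lambda)\big(I-(I-J\Lambda)^{-1}BC\Lambda\big)\approx I-Q .
\end{equation}

It remains to replace $\Lambda$ by copies of $\De$. By the Hahn--Banach theorem, a functional $\ell$ on $E$ of norm at most $1$ has the form $\ell(\De)=\tr(\De Y)$, where $Y$ has trace norm at most $1$. The singular value decomposition of $Y$ gives $\ell(\De)=u^*\De^{(k)}v$ for some vectors $u,v$ of norm at most $1$. Taking direct sums, we obtain $\Lambda=U^*\De^{(m)}V$ with constant contractions $U$ and $V$. Put $K=VK_0U^*$. Lemma \ref{ident}(i) shows that $I-K_0\Lambda\approx I-K\De^{(m)}$.
\end{proof}

\begin{theorem}\label{general}
A normalized square matrix $A$ over $R$ is stable if and only if $A\approx I-K\De^{(m)}$ for some $m\ge1$ and some matrix $K$ over $S$ with $\sup_{\D^-}\|K(\la)\|<1$.
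\end{theorem}

\begin{proof}
The condition is sufficient because equivalence preserves determinants. Suppose that $A$ is stable. By compactness, $A(\la,\rho\De)$ is stable for some $\rho>1$. Propositions \ref{spread} and \ref{linear} give $A(\la,\rho\De)\approx I-K_1\De^{(m)}$ with $\|K_1(\la)\|\le1$ on $\D^-$. Replace $\De$ by $\De/\rho$ and put $K=K_1/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For (1), apply Theorem \ref{general} with $S=\C$ to the $1\times1$ matrix $p$. For (3), take $S$ to be the algebra of rational functions and $A=I-F(\la)\De$.

For (2), suppose that $\det(I-K\De^{(m)})=\chi_M(\De)$ on $E$. Then $\chi_M(\De)\ne0$ whenever $\|K\|\,\|\De\|<1$, and so $\mu_E(M)\le\|K\|$. Conversely, let $t>\mu_E(M)$. Then $\chi_{M/t}$ has no zero in $B_E$, and (1) provides a strict contraction $K_1$ that represents it. The matrix $tK_1$ represents $\chi_M$ and has norm less than $t$.
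\end{proof}

\begin{remark}
When $E$ is the space of diagonal $d\times d$ matrices, $\De^{(m)}$ is a matrix $Z$ as in \eqref{rep}. By scaling, the infimum of $\|K\|$ over all representations \eqref{rep} of $p$ is the reciprocal of the radius of the largest zero-free open polydisc centred at $0$. This determines the constant $\alpha(p)$ of \cite{GKW}. Other choices of $E$ give the Euclidean ball and all products of matrix balls; rectangular blocks are made square by adding zeros.
\end{remark}

\section{The size of a representation}

In this section $S=\C$ and $E$ is the space of diagonal $d\times d$ matrices. We write $\|f\|_1$ for the sum of the moduli of the Taylor coefficients of $f$, and extend this norm to matrices by row and column sums as before. Suppose that $Q(0)=0$ and $\|Q\|_1<1$. We may then use ordinary monomials $cz^\alpha$ in the proof of Proposition \ref{linear}. In that case \eqref{K0} is already a representation \eqref{rep} of $\det(I-Q)$, with $\|K_0\|\le1$. Its size is the sum of the degrees of the monomials that occur in $Q$.

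\begin{proposition}\label{upper}
Let $0<\delta\le1$. Let $p$ have total degree at most $n$, with $p(0)=1$ and no zero in $e^\delta\D^d$. Then $p$ has a representation \eqref{rep} with $\|K\|\le1$ and of size at most $C_d(n/\delta)^{2d+2}$.
\end{proposition}

\begin{proof}
We follow the proof of Proposition \ref{spread} with $G_i(z)=p(iz/N)$. The letter $C$ denotes constants that depend only on $d$. A homogeneous polynomial $f$ of degree $j$ has at most $(j+1)^{d-1}$ terms. By the Cauchy--Schwarz inequality and Parseval's identity,
\begin{equation}\label{CS}
\|f\|_1\le(j+1)^{(d-1)/2}\sup_{\T^d}|f|.
\end{equation}
For each $z\in\T^d$ there are numbers $\gamma_\nu$ with $|\gamma_\nu|\le e^{-\delta}$ such that
\begin{equation}\label{slice}
p(wz)=\prod_{\nu=1}^n(1-\gamma_\nu w)\qquad(w\in\C).
\end{equation}

\emph{Choice of $N$.} Let $\log p=\sum_{j\ge1}L_j$ be the homogeneous expansion. By \eqref{slice}, $|L_j|\le ne^{-j\delta}/j$ on $\T^d$. Since $(i/N)^j-((i-1)/N)^j\le j/N$, we obtain from \eqref{CS}
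\[
\|\log G_i-\log G_{i-1}\|_1\le\frac nN\sum_{j\ge1}(j+1)^{(d-1)/2}e^{-j\delta}\le \frac{Cn}{N}\,\delta^{-(d+1)/2}.
\]
Choose $N\le Cn\delta^{-(d+1)/2}$ so that the left side is at most $\frac14$. Then
\[
\|G_i/G_{i-1}-1\|_1\le e^{1/4}-1<\tfrac13 .
\]

\emph{Choice of the $H_i$.} We have $1-e^{-\delta/2}\ge\delta/3$. Hence \eqref{slice} shows that $|G_i^{\pm1}|\le(3/\delta)^n$ on the polydisc of radius $e^{\delta/2}$. By Cauchy's inequality and \eqref{CS}, the homogeneous part of degree $j$ of $G_i^{\pm1}$ has norm at most $(3/\delta)^n(j+1)^{(d-1)/2}e^{-j\delta/2}$. Put
\[
\Theta=(3/\delta)^n\sum_{j\ge0}(j+1)^{(d-1)/2}e^{-j\delta/4},
\]
so that $\Theta\ge1$ and $\log\Theta\le Cn\log(3/\delta)$. Let $H_i$ be the Taylor polynomial of $1/G_i$ of degree $D$. Then
\[
\|G_i^{\pm1}\|_1\le\Theta,\qquad \|H_i-1/G_i\|_1\le\tau:=\Theta e^{-D\delta/4}.
\]
Choose $D$ with $n\le D\le Cn\delta^{-1}\log(3/\delta)$ so that $\Theta^3\tau\le\frac1{12}$.

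With $\epsilon_i=H_i-1/G_i$ we have
\[
W(G_i,H_i)-G_i\oplus G_i^{-1}=\epsilon_i\begin{bmatrix}-G_i^2&G_i\\-G_i&1\end{bmatrix}.
\]
So each bracket in \eqref{layers} differs by at most $2\Theta^2\tau\le1$ from a diagonal matrix of norm at most $\Theta$. It follows that $\|T-T_\infty\|_1\le6\Theta^3\tau\le\frac12$. Therefore $Q=I-T$ satisfies $\|Q\|_1<1$.

\emph{Counting.} Each row of $Q$ has at most four nonzero entries, and each entry has degree at most $6D$. The size of the representation is thus at most
\[
4N(6D+1)^{d+1}\le Cn^{d+2}\delta^{-3(d+1)/2}\log^{d+1}(3/\delta)\le C(n/\delta)^{2d+2}.\qedhere
\]
\end{proof}

The size cannot stay bounded as $\delta\to0$. The obstruction is of the kind that prevents some hyperbolic polynomials from having definite determinantal representations; compare \cite{Br,NT}. Let
\[
e_2(x)=\sum_{1\le i<j\le5}x_ix_j,\qquad p_0(z)=\tfrac1{10}\,e_2(1-z_1,\dots,1-z_5).
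\]
Then $p_0(0)=1$, and $p_0$ has no zero in $\D^5$. Indeed, $e_2(x)$ is the coefficient of $t^3$ in $\prod_i(t+x_i)$. By the Gauss--Lucas theorem, it is nonzero when every $x_i$ has positive real part.

\begin{proposition}\label{lower}
There is $\eta>0$ with the following property. If $\delta\ge0$ and $p_0$ has a representation \eqref{rep} of size $m$ with $\|K\|\le e^\delta$, then $m^4\delta>\eta^4$.
\end{proposition}

\begin{proof}
Let $\eta$ be small and suppose that $m^4\delta\le\eta^4$. Put $t=\eta/m^2$, so that $\sqrt\delta\le\eta t$. All implied constants below are absolute.

Setting every $z_i$ equal to $w$ gives $\det(I-wK)=(1-w)^2$. Hence, in a suitable orthonormal basis,
\[
K=\begin{bmatrix}K_{11}&K_{12}\\0&K_{22}\end{bmatrix},
\]
where $K_{11}$ is an upper triangular $2\times2$ matrix with unit diagonal and $K_{22}$ is nilpotent. Each row of $K$ has norm at most $e^\delta$. Therefore $K_{11}-I$ and $K_{12}$ are $O(\sqrt\delta)$. Also
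\[
\|(I-K_{22})^{-1}\|\le\sum_{j<m}e^{j\delta}=O(m).
\]

Put $z_i=1-x_i$, so that $Z=I-X$. Here $X$ is linear in $x$ and $\|X\|\le\|x\|_\infty$. Let $X_{11}(x)$ be the leading $2\times2$ block of $X$ in the new basis. For $\|x\|_\infty\le t$,
\[
I-KZ=I-K+KX=\begin{bmatrix}X_{11}+O(\eta t)&O(t)\\O(t)&Y\end{bmatrix},
\]
where $Y=(I-K_{22})(I+O(mt))$. We have $\|Y^{-1}\|=O(m)$ and $\det Y=1+O(m^2t)=1+O(\eta)$. The Schur complement of $Y$ is $X_{11}+O(\eta t+mt^2)=X_{11}+O(\eta t)$. Consequently $\frac1{10}e_2(x)=\det X_{11}(x)+O(\eta t^2)$. By homogeneity,
\begin{equation}\label{close}
\tfrac1{10}e_2(x)-\det X_{11}(x)=O(\eta)\qquad(\|x\|_\infty\le2).
\end{equation}

The linear map $X_{11}$ goes from $\C^5$ to a space of dimension four. It therefore annihilates some $v$ with $\|v\|_\infty=1$. By \eqref{close},
\[
e_2(y+v)-e_2(y-v)=O(\eta)\qquad(\|y\|_\infty\le1).
\]
The left side equals $4y^{T}\beta v$, where the symmetric matrix $\beta$ of $e_2$ has eigenvalues $2$ and $-\frac12$. Its supremum in modulus over these $y$ is at least $4\|\beta v\|_2\ge2$. This is a contradiction when $\eta$ is small.
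\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For the upper bound, apply Proposition \ref{upper} to $p(e^{\delta/2}z)$, with $\delta/2$ in place of $\delta$, and divide the resulting matrix by $e^{\delta/2}$.

The polynomials of degree at most $n$ with $p(0)=1$ form an affine space of dimension $\binom{n+d}d-1$. Those close to $1$ have no zero in $e^\delta\D^d$. The ones that have a representation of size at most $m$ lie in finitely many polynomial images of spaces of dimension at most $m^2$. Such images have measure zero if $m^2<\binom{n+d}d-1$. This gives the first lower bound.

The polynomial $p_0(e^{-\delta}z)$ has no zero in $e^\delta\D^5$. A contractive representation of it gives a representation of $p_0$ with $\|K\|\le e^\delta$; any further variables can be set equal to zero. Proposition \ref{lower} now gives $m_d(n,\delta)\ge\eta\delta^{-1/4}$ for $d\ge5$ and $n\ge2$. The case $\delta=0$ of the same proposition shows that $p_0$ has no contractive representation.
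\end{proof}

\section{Interpolation in convex images of $\G$}

We identify a point $(s,p)$ with the polynomial $z^2-sz+p$, and speak of its roots. The point lies in $\G$ when both roots lie in $\D$. For $a\in\C$, the roots of $(as,a^2p)$ are $a$ times those of $(s,p)$. We keep the notation of Theorem \ref{main3}.

The data \eqref{data} fail to be solvable because of a count of zeros.

\begin{lemma}\label{unsolvable}
No analytic map $h:\D\to\Gamma$ satisfies $h(\la_j)=x_j$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Let $t$ be the positive root of $t^2-rt-\kappa r^2$. Since $\kappa>20/361=(1-r)/r^2$, we have $t>1$. Suppose that $h=(s,p)$ is a solution, and for $0\le a\le1$ put
\[
f_a(\la)=t^2\la^2-at\la s(\la)+a^2p(\la).
\]
Fix $\rho$ with $\max\{1/10,1/t\}<\rho<1$. The roots of $(as(\la),a^2p(\la))$ lie in $\D^-$, while $|t\la|>1$ for $|\la|=\rho$. So no $f_a$ vanishes on this circle. By the argument principle, $f_1$ has as many zeros in $|\la|<\rho$ as $f_0$, namely two. But
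\[
f_1(\la_j)=\la_j^2(t^2-rt-\kappa r^2)=0
\]
at each of the three nodes.
\end{proof}

The same data do have a three-valued solution whose branches meet at the nodes. Let
\[
\pi_0=-1,\qquad \pi_1=(\sqrt3-1)e^{-i\pi/3},\qquad \pi_2=\overline{\pi_1}.
\]
The three points $(1-\omega^l,\pi_l)$ lie in $\Gamma$. Indeed, for $l=0$ the roots are $\pm1$. For $l=1$ they are $e^{-i\pi/6}$ and $(\sqrt3-1)e^{-i\pi/6}$, and for $l=2$ they are the conjugates of these.

Let $q(u)=q_0+q_1u+q_2u^2$ be the polynomial with $q(\omega^l)=\pi_l$ for $l=0,1,2$. Its coefficients are $q_j=\frac13\sum_l\pi_l\omega^{-jl}$. Thus $|q_j|\le1$ and
\[
q_0=\tfrac13(\pi_0+\pi_1+\pi_2)=-\kappa.
\]
Define
\[
H(\la,b)=\big(r(\la-b),\ r^2(q_0\la^2+q_1\la b+q_2b^2)\big),
\]
and let
\[
\Sigma=\{(\la,b)\in\D^-\times\C: b^3=\la^3-10^{-3}\}.
\]
The only point of $\Sigma$ above $\la_j$ is $(\la_j,0)$, and $H(\la_j,0)=x_j$.

\begin{lemma}\label{threevalued}
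$H(\Sigma)$ is a compact subset of $\G$.
\end{lemma}

\begin{proof}
First let $(\la,b)\in\Sigma$ with $|\la|=1$, and put $u=b/\la$. Then $|u^3-1|=10^{-3}$, so that $|u-\omega^l|\le1/2000$ for some $l$. On the circle $|z|=20/19$ we have
\[
|z^2-(1-\omega^l)z+\pi_l|\ge19^{-2}=\tfrac1{361},
\]
whereas
\[
|(u-\omega^l)z+q(u)-q(\omega^l)|\le5|u-\omega^l|\le\tfrac1{400}.
\]
By Rouch\'e's theorem both roots of $(1-u,q(u))$ have modulus less than $1/r$. The roots of $H(\la,b)$ are $r\la$ times these, and so $H(\la,b)\in\G$.

Now let $P(\la,z)$ be the product of the three quadratics that correspond to the points $H(\la,b)$, where $b$ runs over the cube roots of $\la^3-10^{-3}$ with multiplicity. This is a polynomial in $\la$ and $z$, monic in $z$. We have shown that it does not vanish when $|\la|=1$ and $|z|\ge1$. Hence the number of zeros of $P(\cdot,z)$ in $\D$ is the same for all $|z|\ge1$. It is zero for large $z$. Therefore $H(\Sigma)\subset\G$, and $H(\Sigma)$ is compact because $\Sigma$ is.
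\end{proof}

We now average over the sheets, a classical device in function theory on Riemann surfaces (see, for example, \cite{Fo}).

\begin{proof}[Proof of Theorem \ref{main3}]
The first assertion is Lemma \ref{unsolvable}. Given $\iota$, define
\begin{equation}\label{average}
g(\la)=\frac13\sum_{b^3=\la^3-10^{-3}}\iota\big(\la,H(\la,b)\big)\qquad(\la\in\D),
\end{equation}
with the roots counted by multiplicity. This is well defined by Lemma \ref{threevalued}, and it takes values in $\Omega$ by convexity. Away from the nodes the three roots $b$ are locally analytic in $\la$, so $g$ is analytic there. At $\la_j$ all three roots tend to $0$. Hence $g$ is continuous at $\la_j$, with value $\iota(\la_j,x_j)$. The singularities at the nodes are therefore removable.
\end{proof}

\begin{corollary}\label{pick}
Let $\iota$ be any holomorphic map from $\D\times\G$ to the contractions between two Hilbert spaces, and put $\iota_j=\iota(\la_j,x_j)$. Although the data \eqref{data} are unsolvable, the Pick matrix
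\[
\left[\frac{I-\iota_i\iota_j^*}{1-\la_i\overline{\la_j}}\right]_{i,j=0}^2
\]
is positive semidefinite. In particular, these data satisfy $\mathcal C_\nu$ for every $\nu$.
\end{corollary}

\begin{proof}
This is the Pick matrix of the contractive analytic function $g$.
\end{proof}

\begin{remark}
In \cite{ALY13b} solvability is shown to be equivalent to a semidefinite feasibility problem with one rank constraint. Without that constraint, the problem is feasible whenever some analytic function $\Psi:\D^2\to\D^-$ satisfies $\Psi(\cdot,\la_j)=\Phi(\cdot,x_j)$ for all $j$. This follows from Agler's decomposition on the bidisc \cite{AM}. Averaging $\Phi(z,H(\la,b))$ as in \eqref{average} produces such a $\Psi$. So the rank constraint cannot be dropped.
\end{remark}

\begin{corollary}\label{retract}
No domain $\G'$ with $H(\Sigma)\subset\G'\subset\G$ is a holomorphic retract of a convex open subset of a complex Banach space. In particular, $\G$ is not, and $\G$ is not an increasing union of such retracts.
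\end{corollary}

\begin{proof}
Suppose that $\iota:\G'\to\Omega$ and $\rho:\Omega\to\G'$ are holomorphic, that $\Omega$ is convex and that $\rho\circ\iota$ is the identity. Formula \eqref{average} uses only the values of $\iota$ on $H(\Sigma)$. Hence $\rho\circ g$ is defined and solves the problem \eqref{data}, contrary to Lemma \ref{unsolvable}. The last assertion holds because $H(\Sigma)$ is compact.
\end{proof}

The example transfers to the other two standard cases of $\mu$-synthesis. Let $\G_N$ be the symmetrized polydisc, that is, the set of monic polynomials of degree $N$ with all roots in $\D$.

\begin{corollary}
In the tetrablock, and in $\G_N$ for each $N\ge2$, there is an unsolvable three-point problem whose image under every holomorphic map into a convex set is solvable. None of these domains is a holomorphic retract of a convex domain.
\end{corollary}

\begin{proof}
It is enough to map $\G$ holomorphically into the given domain so that the data \eqref{data} remain unsolvable. The rest then follows from Theorem \ref{main3} by composition.

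The tetrablock consists of the points $(M_{11},M_{22},\det M)$ for which $\mu_E(M)<1$, where $E$ is the space of diagonal $2\times2$ matrices. The matrix $\frac12\left[\begin{smallmatrix}z+w&z-w\\z-w&z+w\end{smallmatrix}\right]$ has norm $\max\{|z|,|w|\}$. Hence $(s,p)\mapsto(s/2,s/2,p)$ maps $\G$ into the tetrablock. It has the left inverse $(y_1,y_2,y_3)\mapsto(y_1+y_2,y_3)$, which maps the tetrablock into $\G$. So the data remain unsolvable.

For $\G_N$, multiply each quadratic by $(z-a)^{N-2}$, where $0<a<1$. Suppose that the resulting problem were solvable for a sequence of values of $a$ tending to $1$. By Montel's theorem there would be a monic polynomial $P(\la,z)$ of degree $N$ in $z$, analytic in $\la$ and with all its roots in $\D^-$, such that $P(\la_j,\cdot)$ is $(z-1)^{N-2}$ times the quadratic $x_j$. If $N>2$, then $P(\cdot,1)$ vanishes at $\la_0$ and is the limit of the zero-free functions $P(\cdot,z)$ as $z$ decreases to $1$. By Hurwitz's theorem it vanishes identically. Divide by $z-1$ and repeat. After $N-2$ steps we obtain a solution of \eqref{data} with values in $\Gamma$, contrary to Lemma \ref{unsolvable}.
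\end{proof}

\begin{thebibliography}{99}

\bibitem{AWY} A. A. Abouhajar, M. C. White and N. J. Young, A Schwarz lemma for a domain related to $\mu$-synthesis, {\em J. Geom. Anal.} {\bf 17} (2007) 717--750.

\bibitem{ALY13a} J. Agler, Z. A. Lykova and N. J. Young, Extremal holomorphic maps and the symmetrized bidisc, {\em Proc. London Math. Soc.} {\bf 106} (2013) 781--818.

\bibitem{ALY13b} J. Agler, Z. A. Lykova and N. J. Young, A case of $\mu$-synthesis as a quadratic semidefinite program, {\em SIAM J. Control Optim.} {\bf 51} (2013) 2472--2508.

\bibitem{ALY18} J. Agler, Z. A. Lykova and N. J. Young, Algebraic and geometric aspects of rational $\Gamma$-inner functions, {\em Adv. Math.} {\bf 328} (2018) 133--159.

\bibitem{AM} J. Agler and J. E. McCarthy, Nevanlinna--Pick interpolation on the bidisk, {\em J. Reine Angew. Math.} {\bf 506} (1999) 191--204.

\bibitem{AY04} J. Agler and N. J. Young, The hyperbolic geometry of the symmetrized bidisc, {\em J. Geom. Anal.} {\bf 14} (2004) 375--403.

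\bibitem{AY04T} J. Agler and N. J. Young, The two-by-two spectral Nevanlinna--Pick problem, {\em Trans. Amer. Math. Soc.} {\bf 356} (2004) 573--585.

\bibitem{BW} R. Baran and H. J. Woerdeman, Symmetric Schur-class functions on the bidisk and Schur-class functions on the symmetrized bidisk, arXiv:2601.14397.

\bibitem{Br} P. Br\"and\'en, Obstructions to determinantal representability, {\em Adv. Math.} {\bf 226} (2011) 1202--1212.

\bibitem{Co} C. Costara, The symmetrized bidisc and Lempert's theorem, {\em Bull. London Math. Soc.} {\bf 36} (2004) 656--662.

\bibitem{Do} J. C. Doyle, Analysis of feedback systems with structured uncertainties, {\em IEE Proceedings} {\bf 129} (1982) 242--250.

\bibitem{Ed} A. Edigarian, A note on Costara's paper, {\em Ann. Polon. Math.} {\bf 83} (2004) 189--191.

\bibitem{Fo} F. Forelli, Bounded holomorphic functions and projections, {\em Illinois J. Math.} {\bf 10} (1966) 367--380.

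\bibitem{GKVVW1} A. Grinshpan, D. S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov and H. J. Woerdeman, Stable and real-zero polynomials in two variables, {\em Multidimens. Syst. Signal Process.} {\bf 27} (2016) 1--26.

\bibitem{GKVVW2} A. Grinshpan, D. S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov and H. J. Woerdeman, Contractive determinantal representations of stable polynomials on a matrix polyball, {\em Math. Z.} {\bf 283} (2016) 25--37.

\bibitem{GKW} A. Grinshpan, D. S. Kaliuzhnyi-Verbovetskyi and H. J. Woerdeman, Norm-constrained determinantal representations of multivariable polynomials, {\em Complex Anal. Oper. Theory} {\bf 7} (2013) 635--654; arXiv:1208.2288.

\bibitem{Ka} A. S. Kamara, A counterexample to the $\Gamma$-interpolation conjecture, {\em Ann. Polon. Math.} {\bf 114} (2015).

\bibitem{Ku} A. Kummert, Synthesis of two-dimensional lossless $m$-ports with prescribed scattering matrix, {\em Circuits Systems Signal Process.} {\bf 8} (1989) 97--119.

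\bibitem{Mi} J. Milnor, {\em Introduction to Algebraic $K$-Theory}, Annals of Mathematics Studies {\bf 72}, Princeton University Press, 1971.

\bibitem{NT} T. Netzer and A. Thom, Polynomials with and without determinantal representations, {\em Linear Algebra Appl.} {\bf 437} (2012) 1579--1595.

\bibitem{Tr} S. Treil, The gap between complex structured singular value $\mu$ and its upper bound is infinite, preprint.

\end{thebibliography}
\end{document}
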